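\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{Prop}{Proposition}[subsection]
\newtheorem{Theo}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Def}[Prop]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\qp}{\Q_p}
\newcommand{\zp}{\Z_p}
\newcommand{\Fbar}{\bar{\mathbb F}_p}
\newcommand{\Hecke}{\mathbf T}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\ty}{\mathfrak t}
\newcommand{\mgot}{\mathfrak m}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
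\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Per}{Per}
\newcommand{\matrice}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\title{Non-vanishing of central $L$-values of modular forms over arbitrary totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand{\abstractname}{Résumé}
\begin{abstract}
Soit $F$ un corps totalement réel. Nous montrons que $L(f/F,k/2)\neq0$ pour une proportion positive explicite des formes propres $f$ de niveau $1$ et de grand poids $k\equiv0\bmod 4$. Si la clôture galoisienne de $F$ ne contient aucun corps cyclotomique réel autre que $\Q$, cette proportion est d'au moins un demi, quel que soit le degré de $F$.
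\end{abstract}
\renewcommand{\abstractname}{Abstract}
\begin{abstract}
Let $F$ be a totally real field. We prove that $L(f/F,k/2)\neq0$ for an explicit positive proportion of the eigenforms $f$ of level $1$ and large weight $k\equiv0\bmod 4$. The same then holds for the twists of $f$ by any totally even Artin representation. If the Galois closure of $F$ contains no real cyclotomic field other than $\Q$, the proportion is at least one half, whatever the degree of $F$. If moreover $F$ has odd discriminant, we obtain families of level $2$ in which only boundedly many central values vanish in each weight.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}
\subsection{Special values in families and their non-vanishing}

This article studies the locus where central $L$-values vanish in the spectrum of a $p$-adic Hecke algebra.

Over $\Q$, the critical values of all eigenforms with a given residual representation are governed by a single zeta element with coefficients in the Hecke algebra \cite{Fo,Na,CW}. The resulting Tamagawa number formulas concern non-zero values, so one needs to know how often the central value is non-zero. Over a general totally real field no zeta element is available. In the last remark of \cite{Fo}, O.~Fouquet suggests looking for such objects in the completed cohomology at a split prime. We do not construct them. We show that completed cohomology nevertheless controls the vanishing locus well enough to prove non-vanishing theorems in arbitrarily large degree.

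Let $F$ be a totally real field of degree $d$ with Galois closure $\tilde F$. Every newform $f$ of weight $k\geq2$ has a base change to $F$ \cite[Theorem 1.2]{Die}, so the $L$-function $L(f/F,s)$ is entire. Let $w(F)$ be the largest integer dividing $p^2-1$ for all but finitely many primes $p$ which split completely in $F$. By Chebotarev's theorem, it is the largest $n$ such that $\Gal(\tilde F(\mu_n)/\tilde F)$ is killed by $2$. Thus
\[
w(F)=24\quad\text{unless $\tilde F$ contains $\Q(\sqrt2)$, $\Q(\mu_9)^+$, or $\Q(\mu_\ell)^+$ for a prime $\ell\geq5$.}
\]
Let $\chi_8$ and $\chi_{-4}$ be the characters of $\Q(\sqrt2)$ and $\Q(i)$. The following are two cases of theorem \ref{TheoCorps}.

\begin{Theo}\label{TheoIntro}
For every totally real field $F$, there is a constant $C$ with the following properties.
\begin{enumerate}[(i)]
\item Let $k\equiv0\bmod4$. Among the $k/12+O(1)$ normalized eigenforms $f\in S_k(\SL_2(\Z))$, at least $k/w(F)-C$ satisfy
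\[
L(f/F,k/2)\neq0.
\]
\item Assume that $w(F)=24$ and that the discriminant of $F$ is odd. Put $\chi=\chi_8$ if $k\equiv0\bmod4$ and $\chi=\chi_{-4}$ if $k\equiv2\bmod4$. Then all the newforms $f\in S_k(\Gamma_0(2))$, with at most $C$ exceptions, satisfy
\[
L(f\otimes\chi/F,k/2)\neq0.
\]
\end{enumerate}
\end{Theo}

For $F$ Galois, the same conclusions hold simultaneously for the twists by all Artin representations of $\Gal(F/\Q)$ (corollary \ref{CorArtin}).

When $F=\Q$, the method of mollified moments gives the proportion one half on average over $k$ \cite{IS} and a positive proportion for each large $k$ (see \cite{BF}). For recent work on this case, see also \cite{Pr}. For general $F$, the family has about $k$ members and its analytic conductor is about $k^{2d}$. Once $d$ is large, not even its first moment is accessible. We know of no earlier result which, for a general $F$, provides a single form of level $1$ with $L(f/F,k/2)\neq0$. One expects (i) to hold for almost all $f$, and we do not prove this.

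\subsection{Outline of the proof}
\subsubsection{Completed cohomology and the vanishing locus}

Let $p$ split completely in $F$. By Waldspurger's theorem, central values are detected by toric periods on a definite quaternion algebra over $F$. These periods extend to the vectors of completed cohomology which are fixed by a torus at $p$. We show that the normalizer of the torus acts with multiplicity one on such vectors in a Hecke eigenspace. Nakayama's lemma then shows that, among non-ordinary forms of root number $+1$, the vanishing of $L(f/F,k/2)$ is a Zariski-closed condition on the $p$-adic Hecke algebra.

The density of a Zariski-closed set of forms is the rank of a module over the Iwasawa algebra of a pro-$p$ Iwahori subgroup, divided by $p^2-1$. Since $p$ may be any large split prime, the number of non-vanishing values in weight $k$ is $ck/w(F)+O(1)$ for an \emph{integer} $c$.

The multiplicity one statement is an automorphic counterpart of the local sign decomposition of Burungale, Kobayashi, Nakamura and Ota \cite{BKNO}. It rests on the work of Pa\v{s}k\=unas \cite{Pa10,Pa13} and Pan \cite{Pan}. Restrictions of supersingular representations to tori were studied earlier by S.~Morra. Counting forms of growing weight by means of Iwasawa modules is due to Marshall \cite{Ma}, and we use the sharp bound of Fu \cite{Fu}.

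\subsubsection{Eisenstein congruences and auxiliary primes}

It remains to show that $c>0$. We first find one form of weight $2$ and of large level whose central value over $F$ is non-zero. As in Mazur's work \cite{Maz}, it is congruent to an Eisenstein series. We convert the congruence of Fourier coefficients over $F$ into a congruence of cohomology classes by integral $p$-adic Hodge theory, as Hirano does in \cite{Hir}. We need much less than a congruence between canonically normalized $L$-values, and so we need no hypothesis on torsion or on multiplicities.

The auxiliary primes in the level are chosen split in $F$. We then remove them one at a time, by deforming $p$-adically at the prime $p$ to be removed. This borrows the idea of killing ramification from Khare and Wintenberger \cite{KW}.

\subsubsection{Organization of the article}

Section \ref{SecLocal} is local. Section \ref{SecHecke} proves that the vanishing locus is closed. Section \ref{SecEis} constructs the form of weight $2$. Section \ref{SecMain} contains the general statement, examples and the proof. The appendix deals with Iwasawa modules.

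\subsubsection*{Notations}

We fix isomorphisms $\C\simeq\bar\Q_p$ for all $p$. A prime is \emph{split} if it is at least $5$ and splits completely in $F$. For $k\geq2$ even, $V_k$ is the representation $\Sym^{k-2}\otimes\det^{1-k/2}$ of $\PGL_2$. The Steinberg representation is written $\St$. If $f$ is a newform of trivial character, $\pi(f)$ is the associated representation of $\PGL_2(\A_\Q)$. For such a $\pi$, we write $\rho_\pi$ for its $p$-adic Galois representation, $\varepsilon(\pi)$ for its root number and $\pi_F$ for its base change. Automorphic $L$-functions have their center at $1/2$. The letter $E$ denotes a sufficiently large finite extension of $\qp$, with ring of integers $\Ocal$ and maximal ideal $\mgot_E$.

\section{Toric vectors in representations of $\PGL_2(\qp)$}\label{SecLocal}
\subsection{Principal series and classical vectors}

Let $p\geq5$ and $G=\PGL_2(\qp)$. Fix $u\in\zp^\times$ and put
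\[
\varpi=\matrice{0}{1}{pu}{0},\qquad\gamma=1+\varpi,\qquad j=\matrice{1}{0}{0}{-1}.
\]
The compact torus $T=\qp[\varpi]^\times/\qp^\times$ is the product of $\langle\varpi\rangle\simeq\Z/2\Z$ and of the group $T_1\simeq\zp$ topologically generated by $\gamma$. Conjugation by $j$ inverts $T$. If $\tau$ is a representation of $G$ and $s=\pm1$, we put
\[
\tau^{s}=\{x\in\tau^T\mid jx=sx\}.
\]

For a character $\chi$ of $\qp^\times$, let $\Ind(\chi)$ be the space of smooth (or continuous, according to the context) functions $\phi$ on $G$ such that $\phi\bigl(\bigl(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\bigr)g\bigr)=\chi(a)\phi(g)$. The group $T$ acts simply transitively on $\mathbb P^1(\qp)$, so restriction identifies $\Ind(\chi)$ with a space of functions on $T$. Hence, over any field of coefficients,
\begin{equation}\label{EqInd}
\Ind(\chi)^T\text{ is a line, on which $j$ acts by $\chi(-1)$.}
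\end{equation}

\begin{Lem}\label{LemClassique}
Let $\pi_p$ be either an irreducible unramified principal series, or $\St\otimes\psi$ with $\psi$ quadratic and $\psi(-pu)=-1$. Put $\varepsilon(\pi_p)=1$ in the first case and $\varepsilon(\pi_p)=\psi(-1)$ in the second. Then $(\pi_p\otimes V_k)^T$ is a line, on which $j$ acts by $(-1)^{k/2-1}\varepsilon(\pi_p)$.
\end{Lem}
\begin{proof}
No non-trivial algebraic character of $T$ is smooth, so this space is $\pi_p^T\otimes V_k^T$. The factor $\pi_p^T$ is given by \eqref{EqInd}. In the second case, we use that $\St\otimes\psi$ is the quotient of $\Ind(\psi)$ by $\psi\circ\det$, which is non-trivial on $T$. The line $V_4^T$ in the adjoint representation is spanned by $\varpi$, on which $j$ acts by $-1$. Its $(k/2-1)$-th power spans $V_k^T$.
\end{proof}

For each non-trivial quadratic $\psi$, there is a $u$ with $\psi(-pu)=-1$. The sign $\varepsilon(\pi_p)$ is the local root number of $\pi_p$.

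\subsection{Multiplicity one}

\begin{Lem}\label{LemSupersingulier}
If $\tau$ is a supersingular representation of $G$ over $\Fbar$, then $\dim\tau^s\leq1$ for $s=\pm1$.
\end{Lem}
\begin{proof}
Let $I$ be the Iwahori subgroup, $I_1$ its pro-$p$ part, $U\simeq\zp$ its upper unipotent subgroup and $H$ its diagonal subgroup of order $p-1$. We use \cite[Theorem 1.2, Lemma 4.6, Proposition 4.7 and Lemma 4.10]{Pa10}, which give the following.
\begin{enumerate}
\item The space $\tau^{I_1}$ is the direct sum of two $H$-stable lines $L_1,L_2$ exchanged by $\varpi$.
\item There is an $I$-stable subspace $M=M_1\oplus M_2$ with $M+\varpi M=\tau$ and $M\cap\varpi M=\tau^{I_1}$.
\item Each $M_i$ is $I$-stable and is an injective envelope of $L_i$ as a representation of $U$.
\end{enumerate}

We claim that $M_i^{T_1}=L_i$. For each $n\geq0$, $M_i$ has a unique $U$-stable subspace $M_{i,n}$ of dimension $n$. It is stable under $H$ by uniqueness. It is stable under $I_1$ because every finite-dimensional $I_1$-stable subspace has a full $I_1$-stable flag. The group $I_1$ acts on $M_{i,n+1}/M_{i,n-1}$ through a homomorphism $I_1\to\Fbar$ which is an eigenvector for $H$ and is non-trivial on $U$. The space $\Hom(I_1,\Fbar)$ is spanned by the two maps sending $\bigl(\begin{smallmatrix}*&b\\pc&*\end{smallmatrix}\bigr)$ to $b$ and to $c$ \cite[Proposition 5.2]{Pa10}. Their eigencharacters under $H$ are distinct, since $p\geq5$. Our homomorphism is therefore a non-zero multiple of the first map, and does not vanish at $\gamma$. So $\gamma-1$ induces isomorphisms $M_{i,n+1}/M_{i,n}\simeq M_{i,n}/M_{i,n-1}$ for all $n\geq1$, which proves the claim.

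The element $j\in H$ commutes with $\varpi$ in $G$, so it acts on $\tau^{I_1}$ by a scalar $s_0=\pm1$. The map $x\mapsto x+\varpi x$ gives an exact sequence of representations of $T_1\rtimes\langle j\rangle$
\[
0\longrightarrow L\longrightarrow M\longrightarrow\tau^{\varpi=1}\longrightarrow0,
\]
where $L$ is the line $(\tau^{I_1})^{\varpi=-1}$. Taking $T_1$-invariants, we get an exact sequence
\[
0\longrightarrow\tau^{I_1}/L\longrightarrow\tau^T\longrightarrow\Hom(T_1,L).
\]
The outer terms are lines, on which $j$ acts by $s_0$ and by $-s_0$.
\end{proof}

It follows that $\tau^T$ is finite-dimensional for every irreducible admissible $\tau$ over $\Fbar$. For the twists of $\St$, use \eqref{EqInd} and the finiteness of $H^1(T,\chi\circ\det)$.

\begin{Prop}\label{PropMultUn}
Let $\Pi$ be an absolutely irreducible, non-ordinary, admissible unitary Banach representation of $G$ over $E$. After enlarging $E$, there is an open bounded $G$-stable lattice $\Theta\subset\Pi$ whose reduction $\bar\Theta$ satisfies $\dim\bar\Theta^s\leq1$ for $s=\pm1$.
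\end{Prop}
\begin{proof}
Let $\omega$ be the mod $p$ cyclotomic character. By \cite[\S11]{Pa13}, the semisimplified reduction of $\Pi$ is either supersingular or equal to that of $\Ind(\chi)\oplus\Ind(\chi^{-1}\omega)$ for some $\chi$. The first case is lemma \ref{LemSupersingulier}. In the second, $\chi$ and $\chi^{-1}\omega$ take opposite values at $-1$. By \eqref{EqInd} and left exactness, it suffices to find $\Theta$ such that $\bar\Theta$ is an extension of one of these two induced representations by the other. If both are irreducible, any lattice will do.

Otherwise we may assume that $\chi^2=1$. The constituents are then $\chi\circ\det$, $\St\otimes\chi$ and the irreducible representation $\tau=\Ind(\chi\omega)$. Choose $\Theta$ such that $\bar\Theta$ has socle $\tau$. The Schikhof dual of such a lattice is the image of a non-zero map from a projective envelope of $\tau^\vee$ to the dual of any lattice \cite[\S4]{Pa13}. By \cite[\S10.1]{Pa13},
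\[
\Ext^1_G(\St\otimes\chi,\tau)=0,\qquad\dim\Ext^1_G(\St\otimes\chi,\chi\circ\det)=1.
\]
The first equality shows that $\St\otimes\chi$ does not embed in $\bar\Theta/\tau$. So $\bar\Theta/\tau$ is the non-split extension of $\St\otimes\chi$ by $\chi\circ\det$, which is $\Ind(\chi)$.
\end{proof}

\section{Central values and Hecke rings}\label{SecHecke}
\subsection{Families of modular forms}

\begin{Def}
A \emph{type} $\ty$ is a finite set $S$ of primes unramified in $F$, together with characters $\psi_q:\Q_q^\times\to\{\pm1\}$ for $q\in S$, such that $\psi_q\circ N_{F_v/\Q_q}\neq1$ for every place $v\mid q$ of $F$. We denote by $\Acal_k(\ty)$ the set of cuspidal representations $\pi$ of $\PGL_2(\A_\Q)$ which are holomorphic of weight $k$, are unramified outside $S$ and satisfy $\pi_q\simeq\St\otimes\psi_q$ for $q\in S$.
\end{Def}

For $S=\varnothing$, these are the eigenforms of level $1$. The dimension formulas for Atkin--Lehner eigenspaces give
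\[
\#\Acal_k(\ty)=\frac{k}{12}\prod_{q\in S}\frac{q-1}{2}+O(1).
\]
Every $\pi\in\Acal_k(\ty)$ has root number
\begin{equation}\label{EqSigne}
\varepsilon(\pi)=(-1)^{k/2}\prod_{q\in S}\psi_q(-1).
\end{equation}
We say that $k$ is \emph{$\ty$-even} if this sign is $+1$. We say that $\pi$ is \emph{good} if $\varepsilon(\pi)=+1$ and $L(\pi_F,1/2)\neq0$.

In the rest of section \ref{SecHecke}, the degree $d$ is even, $\ty$ is a type and $p\notin S$ is a split prime. We fix a non-trivial quadratic character $\psi_p$ of $\qp^\times$ and choose $u$ with $\psi_p(-pu)=-1$. Let $\ty'$ be the type obtained by adding $(p,\psi_p)$ to $\ty$, and let $\Acal$ be the union of all the $\Acal_k(\ty)$ and $\Acal_k(\ty')$.

\subsection{Completed cohomology and toric periods}
\subsubsection{Hecke eigenspaces}

Let $B$ be the quaternion algebra over $F$ ramified exactly at the infinite places. Away from $p$, the conductor of $\pi_F$ is the same for all $\pi\in\Acal$. Let $U^p$ be the corresponding subgroup of type $\Gamma_0$ and put
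\[
X=B^\times\backslash(B\otimes_F\A_{F,f})^\times/\A_{F,f}^\times U^p.
\]
Let $\Ccal(R)$ be the module of continuous functions from $X$ to $R$. Then $\Ccal(E)$ is an admissible unitary Banach representation of $G^d=\prod_{v\mid p}G$. Let $\Hecke_F$ be the completed Hecke algebra over $\zp$ generated by the operators $T_v$ for $v$ not above $S\cup\{p\}$. It is a compact semi-local ring.

Each $\pi\in\Acal$ gives a continuous homomorphism $x_\pi:\Hecke_F\to E$, the system of eigenvalues of $\pi_F$. Let $\Ccal(E)[x_\pi]$ be its eigenspace. By the Jacquet--Langlands correspondence, strong multiplicity one and the theory of newforms, its locally algebraic vectors are
\begin{equation}\label{EqAlg}
\Ccal(E)[x_\pi]^{\mathrm{alg}}\simeq(\pi_p\otimes V_k)^{\otimes d}.
\end{equation}
By lemma \ref{LemClassique}, the $T^d$-invariants of \eqref{EqAlg} form a line. Let $\varphi_\pi$ be a generator.

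Put $s=-\prod_{q\in S}\psi_q(-1)$. Let $\Ccal(R)^s$ be the module of $T^d$-invariant functions on which each of the $d$ copies of $j$ acts by $s$. Lemma \ref{LemClassique} and \eqref{EqSigne} show that
\begin{equation}\label{EqMemeSigne}
\varphi_\pi\in\Ccal(E)^s\quad\text{for every $\pi\in\Acal$ with $\varepsilon(\pi)=+1$.}
\end{equation}

We use local-global compatibility in the following form. It requires no hypothesis on the residual representation.

\begin{Theo}[Pa\v{s}k\=unas, Pan]\label{TheoPan}\leavevmode
\begin{enumerate}
\item For each maximal ideal $\mgot$ of $\Hecke_F$, the representation $\Ccal(\Fbar)[\mgot]$ of $G^d$ has finite length. Its constituents are tensor products of irreducible admissible representations of $G$.
\item If $\rho_\pi|_{G_{\qp}}$ is absolutely irreducible, then $\Ccal(E)[x_\pi]\simeq(\Pi^{\hat\otimes d})^{\oplus m}$ for some $m\geq1$, where $\Pi$ is an absolutely irreducible non-ordinary admissible unitary Banach representation of $G$.
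\end{enumerate}
\end{Theo}
\begin{proof}
See \cite[Theorem 3.5.5]{Pan} and its corollaries in \cite[\S3.5]{Pan}. Assertion 1 expresses the fact that the module of homomorphisms from a projective generator of the block to completed homology is finitely generated over the Hecke algebra. For assertion 2, compare also \cite[Theorem 7.1]{PT}.
\end{proof}

\begin{Cor}\label{CorFibre}
The $\Hecke_F$-module $\Mcal=\Hom_{\zp}(\Ccal(\zp)^s,\zp)$ is finitely generated. If $\pi\in\Acal$ and $\rho_\pi|_{G_{\qp}}$ is absolutely irreducible, then $\Mcal\otimes_{\Hecke_F,x_\pi}E$ has dimension at most $1$.
\end{Cor}
\begin{proof}
The module $\Mcal$ is compact, and $\Mcal/\mgot\Mcal$ is dual to a subspace of $\Ccal(\mathbb F_p)[\mgot]^{T^d}$. This space is finite by theorem \ref{TheoPan} and the remark after lemma \ref{LemSupersingulier}. The topological Nakayama lemma gives the first assertion.

The dual of $\Mcal\otimes_{x_\pi}E$ is $\Ccal(E)^s[x_\pi]$. Since \eqref{EqAlg} is irreducible, $m=1$ in theorem \ref{TheoPan}. Let $\Theta$ be as in proposition \ref{PropMultUn}. The lattice $\Theta^{\hat\otimes d}$ has reduction $\bar\Theta^{\otimes d}$, so the dimension of $\Ccal(E)^s[x_\pi]$ is at most $(\dim\bar\Theta^s)^d\leq1$.
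\end{proof}

\subsubsection{Periods}

Let $K/F$ be a totally imaginary quadratic extension, with character $\eta$. Assume that the places above $S$ split in $K$ and that $K_v\simeq\qp[\varpi]$ for all $v\mid p$. Embed $K$ in $B$, and choose the isomorphisms $B_v\simeq M_2(\qp)$ so that $K_v$ goes to $\qp[\varpi]$. This choice does not affect $\Hecke_F$. For $g\in(B\otimes_F\A_{F,f}^{p})^\times$ and $\varphi\in\Ccal(E)^{T^d}$, put
\[
\Per_{K,g}(\varphi)=\int_{K^\times\A_{F,f}^\times\backslash\A_{K,f}^\times}\varphi(tg)\,dt.
\]
The integrand factors through a finite quotient which does not depend on $\varphi$, and we use the counting measure on that quotient. So $\Per_{K,g}$ defines an element of $\Mcal$.

Up to a non-zero constant, $\Per_{K,g}(\varphi_\pi)$ is the complex toric period of a vector in the transfer of $\pi_F$ to $B$. This vector is $K_v^\times$-invariant for $v\mid p\infty$, and is the translate by $g$ of the new vector elsewhere. Such translates span the representation away from $p\infty$. Waldspurger's theorem \cite{Wa85} therefore gives, for $\pi\in\Acal$,
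\begin{equation}\label{EqWald}
\Per_{K,g}(\varphi_\pi)\neq0\text{ for some $g$}\iff L(\pi_F,1/2)\,L(\pi_F\otimes\eta,1/2)\neq0.
\end{equation}
The local conditions of that theorem are satisfied. Indeed, $K_v$ is split above $S$, there is an invariant vector above $p\infty$, and $\pi_{F,v}$ is a principal series at the other places.

\begin{Lem}\label{LemPeriode}
If $\pi\in\Acal$ is good, there exist $K$ and $g$ such that $\Per_{K,g}(\varphi_\pi)\neq0$.
\end{Lem}
\begin{proof}
For every $K$ as above, these local conditions and the theorem of Tunnell and Saito give $\varepsilon(\pi_F)\varepsilon(\pi_F\otimes\eta)=(-1)^d=1$. As $L(\pi_F,1/2)\neq0$, we get $\varepsilon(\pi_F\otimes\eta)=1$. By \cite[Théorème 4]{Wa91} or \cite[Theorem B]{FH}, some $K$ with the prescribed behaviour above $S\cup\{p,\infty\}$ then satisfies $L(\pi_F\otimes\eta,1/2)\neq0$. Apply \eqref{EqWald}.
\end{proof}

\subsection{Propagation of non-vanishing}
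\subsubsection{Non-ordinary points}

\begin{Prop}\label{PropOuvert}
Let $\pi\in\Acal$ be good, with $\rho_\pi|_{G_{\qp}}$ absolutely irreducible. There exists $t\in\Hecke_F$ with $x_\pi(t)\neq0$ such that every $\pi'\in\Acal$ with $\varepsilon(\pi')=+1$ and $x_{\pi'}(t)\neq0$ is good.
\end{Prop}
\begin{proof}
Let $\Per=\Per_{K,g}$ be given by lemma \ref{LemPeriode}. By \eqref{EqMemeSigne}, its image in $\Mcal\otimes_{x_\pi}E$ is non-zero. By corollary \ref{CorFibre}, this image is a generator. Nakayama's lemma, applied to the localization of $\Mcal$ at $\ker x_\pi$, gives $t\in\Hecke_F$ with
\[
x_\pi(t)\neq0,\qquad t\Mcal\subset\Hecke_F\cdot\Per.
\]
Let $\pi'\in\Acal$ satisfy $\varepsilon(\pi')=+1$ and $L(\pi'_F,1/2)=0$. Then $\varphi_{\pi'}$ is an eigenvector in $\Ccal(E)^s$, and $\Per(\varphi_{\pi'})=0$ by \eqref{EqWald}. Hence $x_{\pi'}(t)\,\mu(\varphi_{\pi'})=0$ for all $\mu\in\Mcal$, and so $x_{\pi'}(t)=0$.
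\end{proof}

\subsubsection{Ordinary points of weight two}

The form of section \ref{SecEis} is ordinary at its auxiliary primes, so it needs a separate argument. Put $M=\prod_{q\in S}q$.

\begin{Prop}\label{PropOrdinaire}
Let $f\in S_2(\Gamma_0(Mp))$ be a newform with $a_q(f)=1$ for all $q\mid Mp$. Let $\psi$ be a quadratic Dirichlet character, unramified outside $S$, whose local component at each $q\mid Mp$ is $\psi_q$. If $\pi=\pi(f)\otimes\psi$ is good, then $\Acal_k(\ty)$ has a good element for some $k>2$.
\end{Prop}
\begin{proof}
Put $k_n=2+2(p-1)p^n$. For $n$ large, Hida theory \cite{Hi} gives ordinary newforms $f_n\in S_{k_n}(\Gamma_0(M))$, with coefficients in a fixed $E$, whose ordinary $p$-stabilizations converge to $f$. In particular, their unit roots $\alpha_n$ tend to $1$. For $q\in S$, the numbers $a_q(f_n)=\pm q^{k_n/2-1}$ tend to $1$, so the sign is eventually $+$. Thus $\pi_n=\pi(f_n)\otimes\psi$ belongs to $\Acal_{k_n}(\ty)$. Its root number is $+1$, as $k_n\equiv2\bmod4$ and $\psi_p(-1)=1$.

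Define unitary characters $\chi_n$ of $\qp^\times$ by $\chi_n(p)=\psi(p)\alpha_n^{-1}$ and $\chi_n(a)=a^{1-k_n/2}$ for $a\in\zp^\times$. They converge uniformly to $\psi_p$. The continuous induction $\Ind(\chi_n)$ contains $\pi_{n,p}\otimes V_{k_n}$ and is its universal unitary completion \cite[Proposition 2.2.1]{BE}. So \eqref{EqAlg} extends to a continuous $G^d$-equivariant map
\[
\Phi_n:\Ind(\chi_n)^{\hat\otimes d}\longrightarrow\Ccal(E)[x_{\pi_n}].
\]
We identify its source with the space of continuous functions on $T^d$, and scale $\Phi_n$ to have norm $1$. By \eqref{EqInd} and lemma \ref{LemClassique}, the image $\Phi_n(\mathbf 1)$ of the constant function is a multiple of $\varphi_{\pi_n}$.

Fix $r\geq1$. For $n$ large, $\Phi_n$ modulo $\mgot_E^r$ is an equivariant map from the reduction of $\Ind(\psi_p)^{\otimes d}$ to $\Ccal(\Ocal/\mgot_E^r)$. The source is finitely generated and the target is admissible, so there are only finitely many such maps. A subsequence of $(\Phi_n)$ therefore converges in norm to an equivariant map of norm $1$
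\[
\Phi:\Ind(\psi_p)^{\hat\otimes d}\longrightarrow\Ccal(E)[x_\pi].
\]
Smooth vectors are dense in its source, so $\Phi$ maps them onto the irreducible representation \eqref{EqAlg}. Taking $T^d$-invariants is exact on smooth representations over $E$, so $\Phi(\mathbf 1)$ is a non-zero multiple of $\varphi_\pi$.

Let $K$ and $g$ be given by lemma \ref{LemPeriode} for $\pi$. Then $\Per_{K,g}(\Phi(\mathbf 1))\neq0$, so $\Per_{K,g}(\Phi_n(\mathbf 1))\neq0$ for some $n$. By \eqref{EqWald}, $\pi_n$ is good.
\end{proof}

\section{An Eisenstein congruence}\label{SecEis}
\subsection{Statement and choice of a character}

\begin{Prop}\label{PropExistence}
Assume that $d$ is even and let $\ty$ be a type. There is a type $\ty_0$, obtained by adding to $\ty$ one or two split primes, such that $\Acal_k(\ty_0)$ has a good element for some $k>2$.
\end{Prop}

The proof occupies the rest of this section. Put $M=\prod_{q\in S}q$. The field $\tilde F\cap\Q(\mu_{4M})$ is real and unramified at $S$, so it equals $\Q$. Hence every invertible class modulo $4M$ contains infinitely many split primes.

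Let $\Q_q(\sqrt{\delta_q})$ be the extension attached to $\psi_q$, and let $a$ be the product of the $q\in S$ for which $\delta_q$ has odd valuation. Choose a split prime $D\notin S$ such that $-aD\in\delta_q\Q_q^{\times2}$ for all $q\in S$, and such that $-aD\equiv1\bmod4$ if $2\notin S$. Let $\psi$ be the character of $\Q(\sqrt{-aD})$. It is odd, has components $\psi_q$ at $S$, is ramified at $D$ and is unramified at the other primes.

Let $S_0$ be $S\cup\{D\}$, enlarged if necessary by one split prime $q$ with $\psi(q)=-1$, so that $\#S_0$ is even. Such primes exist because $\tilde F$ is real. The components of $\psi$ at $S_0$ define the type $\ty_0$. Put $M_0=\prod_{q\in S_0}q$.

We will find a split prime $N\notin S_0$ with $\psi(N)=-1$ and a newform $f\in S_2(\Gamma_0(M_0N))$ such that
\begin{equation}\label{EqBut}
a_q(f)=1\text{ for all }q\mid M_0N,\qquad L\bigl((\pi(f)\otimes\psi)_F,1/2\bigr)\neq0.
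\end{equation}
As $\psi$ is odd, \eqref{EqSigne} gives $\varepsilon(\pi(f)\otimes\psi)=+1$. Proposition \ref{PropOrdinaire}, applied to $\ty_0$ and $p=N$, will then prove proposition \ref{PropExistence}.

\subsection{The Eisenstein class and its period}
\subsubsection{The class}

Fix a sufficiently small level structure at an auxiliary prime outside $S_0$. For a square-free ideal $\mathfrak n\neq1$ prime to it, let $Y(\mathfrak n)$ be the Hilbert modular variety of $\GL_2/F$ with this structure and with level $\Gamma_0(\mathfrak n)$. A Hilbert modular form $h$ of parallel weight $2$ and level $\Gamma_0(\mathfrak n)$ defines a $d$-form $\omega_h=(2\pi i)^dh(z)\,dz$ on $Y(\mathfrak n)$, with logarithmic poles at the boundary.

Let $E_{\mathfrak n}$ be the holomorphic Eisenstein series of parallel weight $2$ and level $\Gamma_0(\mathfrak n)$ with Dirichlet series
\begin{equation}\label{EqEis}
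\zeta_F(s)\zeta_F(s-1)\prod_{v\mid\mathfrak n}(1-Nv^{1-s}).
\end{equation}
Its normalized constant term at each cusp at infinity is $2^{-d}\zeta_F(-1)\prod_{v\mid\mathfrak n}(1-Nv)$.

As an automorphic form, $E_{\mathfrak n}$ comes from a section $\otimes_v\phi_v$, where $\phi_v$ lies in the principal series of smooth measures on $\mathbb P^1(F_v)$. For $v\mid\infty$, $\phi_v$ has weight $2$. For finite $v\nmid\mathfrak n$, it is the spherical vector $\phi_v^0$. For $v\mid\mathfrak n$, it is $\phi_v^0-b_v\phi_v^0$, where $b_v=\operatorname{diag}(\varpi_v^{-1},1)$ and $\varpi_v$ is a uniformizer.

Put $Y_0=Y(M_0)$ and $E_0=E_{M_0}$. Let $\mathcal E\subset H^d(Y_0,\Q)$ be the space of classes of level $\Gamma_0(M_0)$ with the same Hecke eigenvalues as $E_0$, including $U_v=1$ for $v\mid M_0$. We use Harder's description of the cohomology \cite{Ha}. The interior cohomology comes from cusp forms and from characters. It does not meet $\mathcal E$: cusp forms do not have Eisenstein eigenvalues, and $U_v$ has eigenvalues of absolute value $Nv$ on characters. In the boundary cohomology of degree $d$, the corresponding eigenspace is a line. So $\mathcal E$ is a line, spanned over $\C$ by $\omega_{E_0}$. Let $e$ be a generator of its lattice of integral classes.

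\subsubsection{The cycle}

Let $m\equiv1\bmod 8M_0$ be a prime unramified in $F$, and put $F'=F(\sqrt m)$. The places of $F$ above $S_0\cup\{\infty\}$ split in $F'$. The character $\chi=\psi\circ N_{F'/\Q}$ of $\A_{F'}^\times$ is trivial on $\A_F^\times$. Its component $\chi_v$ is non-trivial at each of these places, because $\ty_0$ is a type and $\psi$ is odd.

Embed $F'$ in $M_2(F)$. Let $g\in\GL_2(\A_F)$ be such that $g_\infty^{-1}F'_\infty g_\infty$ is diagonal. Let $U'\subset\A_{F',f}^\times$ be a sufficiently small compact open subgroup. Then $F'^\times\backslash\A_{F'}^\times/F_\infty^\times U'$ is a compact abelian Lie group of dimension $d$, which we orient by an invariant volume form and map to $Y_0$ by $t\mapsto tg$. The sum of its components, weighted by $\chi$, is a class $c\in H_d(Y_0,\Z)$.

\begin{Lem}\label{LemHecke}
We can choose $g$ so that $\langle e,c\rangle\neq0$.
\end{Lem}
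\begin{proof}
Up to a non-zero constant, $\langle e,c\rangle$ is the integral of $E_0(tg)\chi(t)$ over $F'^\times\A_F^\times\backslash\A_{F'}^\times$. By Hecke's unfolding and analytic continuation, this integral equals
\[
\frac{L^\Sigma(\chi,1)}{\zeta_F^\Sigma(2)}\prod_{v\in\Sigma}\int_{F_v'^\times/F_v^\times}\phi_v(tg_v)\chi_v(t)\,dt.
\]
Here $\Sigma$ is a large finite set of places, and we take $g_v=1$ outside $\Sigma$. The first factor is finite and non-zero, since $\chi\neq1$.

The local factor at $v$ is the integral of $\chi_v$, seen as a bounded function on the open orbit of $F_v'^\times$ in $\mathbb P^1(F_v)$, against the measure $g_v\phi_v$. For $v\mid\infty$, it is a non-zero multiple of $\int_{\mathbb R}\operatorname{sgn}(x)(x+i)^{-2}dx=-2i$. For finite $v\nmid M_0$, the translates of $\phi_v$ span all smooth measures. For $v\mid M_0$, they span the smooth measures of total mass zero, and $\chi_v$ is not constant. In both cases, the local factor is non-zero for some $g_v$.
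\end{proof}

From now on $g$, $U'$ and $c$ are fixed.

\subsection{The congruence}
\subsubsection{Integral comparison}

Let $\ell>d+1$ be a prime which is unramified in $F$ and does not divide the level of $Y=Y(\mathfrak n)$. Then $Y$ has a smooth proper toroidal compactification $\bar Y$ over $\Z_\ell$, whose boundary is a relative normal crossings divisor, and the $q$-expansion principle holds (\cite{Ra}, \cite[\S1]{Dim}). Put
\[
H(Y)=H^d_{\text{ét}}(Y_{\bar\Q_\ell},\Z_\ell)/\text{torsion},\qquad
\mathcal D(Y)=H^d(\bar Y,\Omega^\bullet_{\bar Y}(\log))/\text{torsion}.
\]
By Faltings' theorem \cite[Theorem 5.3]{Fa}, $H(Y)$ is a lattice in a crystalline representation, and $\mathcal D(Y)$ is the corresponding strongly divisible lattice under the exact equivalence of Fontaine and Laffaille \cite{FL}. After inverting $\ell$, this is the de Rham comparison isomorphism, so it commutes with Hecke operators and degeneracy maps.

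Fix a $\Q$-rational generator $e_{\mathrm{dR}}$ of the de Rham realization of $\mathcal E$. Since $E_0$ has algebraic Fourier coefficients, the class of $\omega_{E_0}$ is $\kappa e_{\mathrm{dR}}$ for some $\kappa\in\bar\Q^\times$. We fix a prime $\ell\geq5$ as above for $Y_0$, so large that the following conditions hold.
\begin{enumerate}
\item The prime $\ell$ is different from $m$ and does not divide $\langle e,c\rangle$.
\item The number $\zeta_F(-1)$ is $\ell$-integral and $\kappa$ is a unit above $\ell$.
\item The class $e_{\mathrm{dR}}$ belongs to $\mathcal D(Y_0)$ but not to $\ell\mathcal D(Y_0)$.
\end{enumerate}
The saturated sublattices $\Z_\ell e\subset H(Y_0)$ and $\Z_\ell e_{\mathrm{dR}}\subset\mathcal D(Y_0)$ then correspond to each other.

\subsubsection{The cusp form}

The largest subfield of $\tilde F(\sqrt m,\mu_\ell)$ unramified at $\ell$ is real, so it does not contain $\sqrt{-aD}$. By Chebotarev's theorem, there are arbitrarily large primes $N$ such that
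\[
N\equiv1\bmod\ell,\qquad N\text{ splits completely in }F',\qquad\psi(N)=-1.
\]
Fix one such $N$, prime to the level of $Y_0$, above which $g$ is trivial, $U'$ is maximal and the embedding of $F'$ is integral.

Consider the definite quaternion algebra over $\Q$ of discriminant $M_0N$. By Eichler's formula, the mass of its set of ideal classes is $\frac1{12}\prod_{q\mid M_0N}(q-1)$, which is divisible by $\ell$. The mass of each single class is an $\ell$-adic unit. So the constant function $1$ is congruent modulo $\ell$ to a $\Z_\ell$-valued function orthogonal to the constants. The Deligne--Serre lemma and the Jacquet--Langlands correspondence give a newform $f\in S_2(\Gamma_0(M_0N))$ and a prime $\lambda$ above $\ell$ such that
\[
a_q(f)\equiv1+q\bmod\lambda\quad(q\nmid M_0N),\qquad a_q(f)=1\quad(q\mid M_0N).
\]

Put $Y_1=Y(M_0N)$ and $E_1=E_{M_0N}$, and let $f_F$ be the normalized newform of $\pi(f)_F$. Its Euler factors are congruent modulo $\lambda$ to those of \eqref{EqEis}. The constant terms of $E_1$ at infinity are divisible by $\ell$, since $N\equiv1\bmod\ell$. Every component of $Y_1$ has a cusp at infinity. So the $q$-expansion principle gives, after a finite extension of scalars,
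\begin{equation}\label{EqCongruence}
\omega_{E_1}\equiv\omega_{f_F}\bmod\lambda\quad\text{in }H^0(\bar Y_1,\Omega^d(\log)).
\end{equation}

\subsubsection{End of the proof of proposition \ref{PropExistence}}

For a set $J$ of places of $F$ above $N$, let $\beta_J:Y_1\to Y_0$ be right translation by $\prod_{v\in J}b_v$. Put $\Psi=\sum_J(-1)^{\#J}\beta_J^*$, so that $\Psi\omega_{E_0}=\omega_{E_1}$.

For $v\mid N$, replace $g_v$ by an element of $\GL_2(\Ocal_{F,v})$ such that $g_v^{-1}F'_vg_v$ is diagonal. This does not change $c$, and the map $t\mapsto tg$ now also defines a class $c_1\in H_d(Y_1,\Z)$. The element $g_vb_vg_v^{-1}$ belongs to $F_v'^\times$, and $\chi$ takes the value $\psi(N)=-1$ on it. Hence $\beta_{J*}c_1=(-1)^{\#J}c$ and
\begin{equation}\label{EqUnite}
\langle\Psi e,c_1\rangle=2^d\langle e,c\rangle\not\equiv0\bmod\ell.
\end{equation}

Let $W\subset H^d(Y_1,\Q)$ be the sum of the isotypic components of the $\pi(f')_F$, where $f'$ runs over the Galois conjugates of $f$. Let $H'$ and $\mathcal D'$ be the quotients of $H(Y_1)$ and $\mathcal D(Y_1)$ by their intersections with the realizations of $W$. These two lattices correspond under the equivalence of Fontaine and Laffaille.

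The class of $\omega_{f_F}$ has image zero in $\mathcal D'$ after extension of scalars. So \eqref{EqCongruence} shows that the image of $\Psi e_{\mathrm{dR}}$ lies in $\ell\mathcal D'$. In other words, $\ell^{-1}\Psi$ is a morphism of strongly divisible lattices from $\Z_\ell e_{\mathrm{dR}}$ to $\mathcal D'$. It therefore maps $\Z_\ell e$ to $H'$.

If $c_1$ were orthogonal to $W$, it would define a linear form $H'\to\Z_\ell$, and $\langle\Psi e,c_1\rangle$ would be divisible by $\ell$. This contradicts \eqref{EqUnite}. So, for some conjugate $f'$, a vector of $\pi(f')_F$ has a non-zero period against $\chi$ on $F'^\times\A_F^\times\backslash\A_{F'}^\times$. By \cite{Wa85}, $L(\pi(f')_{F'}\otimes\chi,1/2)\neq0$. This value has $L((\pi(f')\otimes\psi)_F,1/2)$ as a factor, so $f'$ satisfies \eqref{EqBut}.\qed

\section{Main results and their proofs}\label{SecMain}
\subsection{The main theorem}
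\subsubsection{Statement}

\begin{Theo}\label{TheoCorps}
Let $F$ be a totally real field and let $\ty$ be a type. For $k$ a $\ty$-even weight, let $n_k$ be the number of $\pi\in\Acal_k(\ty)$ such that $L(\pi_F,1/2)\neq0$. Then
\[
n_k\geq\frac{k}{w(F)}-O(1).
\]
If $[F:\Q]$ is even, there is an integer $c\geq1$ such that $n_k=ck/w(F)+O(1)$. The implied constants depend only on $F$ and $\ty$.
\end{Theo}

\begin{Cor}\label{CorDeux}
If $S=\{2\}$ and $w(F)=24$, then the number of $\pi\in\Acal_k(\ty)$ with $L(\pi_F,1/2)=0$ is bounded as $k$ runs over the $\ty$-even weights.
\end{Cor}
\begin{proof}
In this case $\#\Acal_k(\ty)=k/24+O(1)$.
\end{proof}

Assertion (i) of theorem \ref{TheoIntro} is the case $S=\varnothing$. For assertion (ii), note that a ramified quadratic character of $\Q_2^\times$ defines a type as soon as $2$ is unramified in $F$. The twists by $\chi$ of the newforms of level $2$ form two such families, one for each Atkin--Lehner sign, and corollary \ref{CorDeux} applies to both.

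\begin{Cor}\label{CorArtin}
Let $F/\Q$ be a totally real Galois extension, $\ty$ a type and $k$ a $\ty$-even weight. For at least $k/w(F)-O(1)$ elements $\pi$ of $\Acal_k(\ty)$, the function $L(\pi\otimes\sigma,s)$ is holomorphic and non-zero at $s=1/2$ for every representation $\sigma$ of $\Gal(F/\Q)$.
\end{Cor}
\begin{proof}
The function $L(\pi\otimes\sigma,s)$ is meromorphic by Brauer induction and base change. Suppose that $L(\pi_F,1/2)\neq0$. If $F/F_0$ is cyclic, $L(\pi_F,s)$ is the product of the entire functions $L(\pi_{F_0}\otimes\xi,s)$, where $\xi$ runs over the characters of $\Gal(F/F_0)$. So none of them vanishes at $1/2$. By Artin's induction theorem, a positive multiple of $\sigma$ is an integral combination of representations induced from such characters. The order of $L(\pi\otimes\sigma,s)$ at $1/2$ is therefore zero.
\end{proof}

\subsubsection{Examples}

Let $n\geq3$. By weak approximation, there are totally real fields $F$ of degree $n$ with $\Gal(\tilde F/\Q)\simeq\mathfrak S_n$ which are unramified at $2$ and $5$. The largest abelian subfield of $\tilde F$ is quadratic and is neither $\Q(\sqrt2)$ nor $\Q(\sqrt5)$, so $w(\tilde F)=24$. Let $\sigma$ be an irreducible representation of $\mathfrak S_n$ and let $k\equiv0\bmod4$.
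\begin{enumerate}
\item Up to a bounded error, at least half of the eigenforms $f\in S_k(\SL_2(\Z))$ satisfy $L(f\otimes\sigma,k/2)\neq0$.
\item All but boundedly many newforms $f\in S_k(\Gamma_0(2))$ satisfy $L(f\otimes\chi_8\otimes\sigma,k/2)\neq0$.
\item If the Frobenius element at $2$ has odd order, the unramified quadratic character of $\Q_2^\times$ defines a type. Then all but boundedly many newforms $f\in S_k(\Gamma_0(2))$ of root number $+1$ satisfy $L(f\otimes\sigma,k/2)\neq0$.
\end{enumerate}
These $L$-functions have degree $2\dim\sigma$, which is unbounded.

\subsection{Proof of the main theorem}
\subsubsection{Reduction to even degree}

Suppose that $d$ is odd. Choose a prime $m\equiv1\bmod8\prod_{q\in S}q$ unramified in $F$, and put $F_1=F(\sqrt m)$. The places above $S$ split in $F_1$, so $\ty$ is a type for $F_1$. If $n$ is prime to $m$, then $\tilde F_1\cap\Q(\mu_n)$ is unramified at $m$, so it lies in $\tilde F$. The group $\Gal(\tilde F_1(\mu_m)/\tilde F_1)$ is cyclic of order $(m-1)/2>2$. Hence $w(F_1)=w(F)$. Finally, $L(\pi_{F_1},1/2)\neq0$ implies $L(\pi_F,1/2)\neq0$. We may thus assume that $d$ is even.

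\subsubsection{Counting points on closed subsets}

We return to the setting of section \ref{SecHecke}, with a split prime $p\notin S$. Let $\Ncal$ and $\Hecke$ be the Iwasawa module and the Hecke algebra over $\Q$ attached to $\ty$ and $p$ in proposition \ref{PropModule}. Each $\pi\in\Acal$ of weight $k>2$ gives a continuous homomorphism $t\mapsto t(\pi)$ from $\Hecke$ to $\bar\Q_p$.

\begin{Lem}\label{LemTransfert}
For every $t\in\Hecke_F$, there is $t'\in\Hecke$ such that $t'(\pi)=x_\pi(t)$ for all $\pi\in\Acal$ of weight $k>2$.
\end{Lem}
\begin{proof}
The pairs $(t,t')$ with this property form a closed $\zp$-subalgebra of the compact ring $\Hecke_F\times\Hecke$. Its projection to $\Hecke_F$ is thus closed. It contains each $T_v$: if $v$ lies above $q$, then $x_\pi(T_v)$ is a polynomial in $T_q(\pi)$ with integer coefficients independent of $\pi$. So the projection is surjective.
\end{proof}

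By this lemma, proposition \ref{PropOuvert} attaches an element $t_\pi\in\Hecke$ to each good $\pi\in\Acal$ of weight $k>2$ such that $\rho_\pi|_{G_{\qp}}$ is absolutely irreducible. It satisfies $t_\pi(\pi)\neq0$. Moreover, every $\pi'\in\Acal$ of weight greater than $2$ with $\varepsilon(\pi')=+1$ and $t_\pi(\pi')\neq0$ is good.

Let $\mathfrak a$ be an ideal of $\Hecke$. We apply lemma \ref{LemRang} to $\Ncal$ and to $\Ncal/\mathfrak a\Ncal$. With proposition \ref{PropModule}, this gives
\begin{equation}\label{EqCompte}
\#\{\pi\in\Acal_k(\ty)\mid t(\pi)\neq0\text{ for some }t\in\mathfrak a\}=r(\mathfrak a\Ncal)\,k+O(1),
\end{equation}
where $r(\mathfrak a\Ncal)$ belongs to $(p^2-1)^{-1}\Z$. As $\Ncal$ is torsion-free and $\Hecke$ acts faithfully, $r(\mathfrak a\Ncal)>0$ if $\mathfrak a\neq0$.

\subsubsection{Removal of the auxiliary primes}

Suppose that $\Acal_{k_0}(\ty')$ has a good element $\pi$ for some $k_0>2$. A twist of $\rho_\pi|_{G_{\qp}}$ is semistable and non-crystalline, with Hodge--Tate weights $0$ and $k_0-1>1$. It is therefore absolutely irreducible. Apply \eqref{EqCompte} to the non-zero ideal generated by $t_\pi$. We find that the number of good elements of $\Acal_k(\ty)$ is at least a positive constant times $k$, for all large $\ty$-even $k$. In particular, $\ty$ itself has a good element of weight greater than $2$.

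Start from the type $\ty_0$ of proposition \ref{PropExistence}, and apply this argument successively at each prime of $S_0\setminus S$. For the type $\ty$ of the theorem, we obtain
\begin{equation}\label{EqPositif}
\liminf_k\ n_k/k>0.
\end{equation}

\subsubsection{Integrality of the density}

Now let $p\notin S$ be any split prime. Let $\mathfrak a_p\subset\Hecke$ be the ideal generated by the $t_\pi$, where $\pi$ runs over the good elements of the $\Acal_k(\ty)$, $k>2$, such that $\rho_\pi|_{G_{\qp}}$ is absolutely irreducible.

Let $k>2$ be $\ty$-even and let $\pi\in\Acal_k(\ty)$. If some element of $\mathfrak a_p$ does not vanish at $\pi$, then $\pi$ is good. The converse holds if $\rho_\pi|_{G_{\qp}}$ is absolutely irreducible. As $\rho_\pi$ is crystalline at $p$, this is the case unless $\pi$ is ordinary at $p$. The number of ordinary forms of a given level and weight is bounded independently of the weight \cite{Hi}. Hence \eqref{EqCompte} gives
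\[
n_k=r(\mathfrak a_p\Ncal)\,k+O(1).
\]

So $n_k/k$ has a limit $\delta$, and $(p^2-1)\delta$ is an integer. The number $\delta$ does not depend on $p$. Its denominator thus divides $p^2-1$ for every split prime $p\notin S$, and so divides $w(F)$. By \eqref{EqPositif}, $c=w(F)\delta$ is a positive integer. This proves theorem \ref{TheoCorps}.\qed

\paragraph{Concluding remarks:}
(i) Suppose that $S=\varnothing$, that $d$ is even and that $w(F)=24$. The theorem then says that the limiting proportion of non-vanishing is either $1/2$ or $1$. We have not excluded the first value. Corollary \ref{CorDeux} is sharp because its families are exactly half as large.

(ii) The period $\Per_{K,g}\in\Mcal$ replaces a zeta element here only as far as vanishing is concerned. Comparing it with a fundamental line with coefficients in $\Hecke_F$ would be a self-dual case of the Equivariant Tamagawa Number Conjecture over $F$. We prove nothing about this comparison.

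\appendix
\section{Appendices}
\subsection{Coinvariants of Iwasawa modules}

Let $p\geq5$, $\mathcal K=\PGL_2(\zp)$ and $\Lambda=\zp[[\mathcal K]]$. The pro-$p$ Iwahori subgroup $I_1$ has index $p^2-1$ in $\mathcal K$. It is torsion-free, so $\zp[[I_1]]$ is a noetherian domain. For a finitely generated $\Lambda$-module $\Ncal$, put
\[
r(\Ncal)=\frac{\operatorname{rank}_{\zp[[I_1]]}\Ncal}{p^2-1}.
\]
This function is additive in exact sequences, and $r(\Lambda)=1$. Below, $V_k$ has coefficients in $\qp$.

\begin{Lem}\label{LemRang}
We have $\dim_{\qp}(\Ncal\otimes V_k)_{\mathcal K}=r(\Ncal)\,k+O(1)$.
\end{Lem}
\begin{proof}
If $r(\Ncal)=0$, the coinvariants under the first congruence subgroup already have bounded dimension. This is the case of one factor $\SL_2$ in \cite[Theorem 1.4]{Fu}.

The group $\mathcal K$ has no non-trivial finite normal subgroup, so $\Lambda$ is a prime ring \cite{AB} and its ring of fractions $Q$ is simple artinian. Hence $Q\otimes_\Lambda\Ncal^a\simeq Q^b$ for some integers $a\geq1$ and $b=a\,r(\Ncal)$. Clearing denominators gives maps $\Lambda^b\to\Ncal^a$ and $\Ncal^a\to\Lambda^b$ whose cokernels have rank zero. Coinvariants are right exact and $(\Lambda\otimes V_k)_{\mathcal K}$ has dimension $k-1$. So the first map gives the required upper bound and the second gives the lower bound.
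\end{proof}

\subsection{Completed homology over $\Q$}

\begin{Prop}\label{PropModule}
Let $\ty$, $p$ and $\ty'$ be as in section \ref{SecHecke}. There is a finitely generated $\Lambda$-module $\Ncal$, torsion-free over $\zp[[I_1]]$, with commuting endomorphisms $T_q$ for $q\notin S\cup\{p\}$, such that the following holds for all even $k>2$.
\begin{enumerate}
\item The space $(\Ncal\otimes V_k)_{\mathcal K}\otimes\bar\Q_p$ is a direct sum of eigenlines. There is one for each $\pi\in\Acal_k(\ty)$ and at most one other.
\item The eigenvalues of each $\pi\in\Acal_k(\ty')$ occur in $(\Ncal\otimes V_k)_{\mathcal K'}\otimes\bar\Q_p$ for some open subgroup $\mathcal K'$.
\end{enumerate}
\end{Prop}

We denote by $\Hecke$ the closure of the $\zp$-algebra generated by the $T_q$ in the compact ring $\End_\Lambda(\Ncal)$.

\begin{proof}
Let $\mathbb D$ be the quaternion algebra over $\Q$ whose finite ramified places are those of $S$. Under the Jacquet--Langlands correspondence, $\St\otimes\psi_q$ corresponds to the character $\psi_q\circ\operatorname{Nrd}$ of $\mathbb D_q^\times$. Let $\theta$ be the product of these characters. We take for $\Ncal$ the completed homology \cite{Em} of $\mathbb D^\times/\Q^\times$, with maximal level outside $S\cup\{p\}$ and with coefficients twisted by $\theta$. The arithmetic groups which occur have no element of order $p$, since $p\geq5$.

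If $\#S$ is odd, $\mathbb D$ is definite and we take the homology in degree $0$. It is a finite direct sum of modules $(\Lambda\otimes\theta)_\Gamma$, with $\Gamma$ finite of order prime to $p$. So it is projective, and both assertions follow from the Jacquet--Langlands correspondence.

If $\#S$ is even, we take the homology in degree $1$. By strong approximation, $\Ncal=H_1(\Gamma,\Lambda\otimes\theta)$, where $\Gamma\subset\PGL_2(\mathbb R)$ is the normalizer of a maximal order of $\mathbb D$ modulo $\Q^\times$. The closure of $\Gamma$ in $\mathcal K$ is open. Hence $\Ncal_0=H_0(\Gamma,\Lambda\otimes\theta)$ is finitely generated over $\zp$, and $\mathcal K$ acts on it through a finite quotient. For $k>2$, the homology of an open subgroup $\mathcal K'$ with coefficients in $\Ncal_0\otimes V_k$ therefore vanishes. The Hochschild--Serre spectral sequence then identifies $(\Ncal\otimes V_k)_{\mathcal K'}$ with the first homology group at level $\mathcal K'$ with coefficients in $V_k\otimes\theta$. Both assertions follow from the Eichler--Shimura isomorphism. Each cusp form contributes one line because $\Gamma$ contains elements reversing the orientation. The possible extra line is Eisenstein.

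It remains to check that $\Ncal$ is torsion-free in this case. If $S=\varnothing$, then $\Gamma=\PGL_2(\Z)$ acts on a tree with stabilizers of order prime to $p$, so $\Ncal$ embeds in a projective module. Otherwise $\Gamma$ is cocompact, and Poincaré duality identifies $\Ncal$ with $H^1(\Gamma,\Lambda\otimes\theta')$, where $\theta'$ is $\theta$ times the orientation character. Put $\Ncal'_i=H_i(\Gamma,\Lambda\otimes\theta')$. The universal coefficient spectral sequence gives an exact sequence
\[
\Ext^1_\Lambda(\Ncal'_0,\Lambda)\longrightarrow\Ncal\longrightarrow\Hom_\Lambda(\Ncal'_1,\Lambda).
\]
The first term vanishes, because $\Ncal_0'$ is finitely generated over $\zp$ and $\mathcal K$ has dimension $3$. The last term is torsion-free.
\end{proof}

\begin{thebibliography}{BKNO}
\small
\bibitem[AB]{AB} K.~Ardakov and K.~A.~Brown, \emph{Primeness, semiprimeness and localisation in Iwasawa algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007).
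\bibitem[BF]{BF} O.~Balkanova and D.~Frolenkov, \emph{Moments of $L$-functions and the Liouville--Green method}, J. Eur. Math. Soc. \textbf{23} (2021).
\bibitem[BE]{BE} C.~Breuil and M.~Emerton, \emph{Représentations $p$-adiques ordinaires de $\GL_2(\qp)$ et compatibilité local-global}, Astérisque \textbf{331} (2010).
\bibitem[BKNO]{BKNO} A.~Burungale, S.~Kobayashi, K.~Nakamura and K.~Ota, \emph{A local sign decomposition for symplectic self-dual Galois representations of rank two}, arXiv:2508.17776.
\bibitem[CW]{CW} P.~Colmez and S.~Wang, \emph{Une factorisation de la cohomologie complétée et du système de Beilinson--Kato}, arXiv:2104.09200.
\bibitem[Die]{Die} L.~Dieulefait, \emph{Automorphy of $\mathrm{Symm}^5(\GL(2))$ and base change}, J. Math. Pures Appl. \textbf{104} (2015).
\bibitem[Dim]{Dim} M.~Dimitrov, \emph{Galois representations modulo $p$ and cohomology of Hilbert modular varieties}, Ann. Sci. Éc. Norm. Supér. \textbf{38} (2005).
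\bibitem[Em]{Em} M.~Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. \textbf{164} (2006).
\bibitem[Fa]{Fa} G.~Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.
\bibitem[FL]{FL} J.-M.~Fontaine and G.~Laffaille, \emph{Construction de représentations $p$-adiques}, Ann. Sci. Éc. Norm. Supér. \textbf{15} (1982).
\bibitem[Fo]{Fo} O.~Fouquet, \emph{The Equivariant Tamagawa Number Conjecture for modular motives with coefficients in Hecke algebras}, arXiv preprint, 2016.
\bibitem[FH]{FH} S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. \textbf{142} (1995).
\bibitem[Fu]{Fu} W.~Fu, \emph{Sharp bounds for multiplicities of Bianchi modular forms}, Ann. of Math. \textbf{200} (2024); arXiv:2201.11190.
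\bibitem[Ha]{Ha} G.~Harder, \emph{Eisenstein cohomology of arithmetic groups. The case $\GL_2$}, Invent. Math. \textbf{89} (1987).
\bibitem[Hi]{Hi} H.~Hida, \emph{Galois representations into $\GL_2(\zp[[X]])$ attached to ordinary cusp forms}, Invent. Math. \textbf{85} (1986).
\bibitem[Hir]{Hir} Y.~Hirano, \emph{Congruences between Hilbert modular forms of weight $2$, and special values of their $L$-functions}, arXiv:1707.01314.
\bibitem[IS]{IS} H.~Iwaniec and P.~Sarnak, \emph{The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros}, Israel J. Math. \textbf{120} (2000).
\bibitem[KW]{KW} C.~Khare and J.-P.~Wintenberger, \emph{Serre's modularity conjecture (I)}, Invent. Math. \textbf{178} (2009).
\bibitem[Ma]{Ma} S.~Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on $\GL_2$}, Ann. of Math. \textbf{175} (2012).
\bibitem[Maz]{Maz} B.~Mazur, \emph{On the arithmetic of special values of $L$ functions}, Invent. Math. \textbf{55} (1979).
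\bibitem[Na]{Na} K.~Nakamura, \emph{Zeta morphisms for rank two universal deformations}, Invent. Math. \textbf{234} (2023).
\bibitem[Pan]{Pan} L.~Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. \textbf{35} (2022).
\bibitem[Pa10]{Pa10} V.~Pa\v{s}k\=unas, \emph{Extensions for supersingular representations of $\GL_2(\qp)$}, Astérisque \textbf{331} (2010); arXiv:0710.1053.
\bibitem[Pa13]{Pa13} V.~Pa\v{s}k\=unas, \emph{The image of Colmez's Montreal functor}, Publ. Math. IHÉS \textbf{118} (2013).
\bibitem[PT]{PT} V.~Pa\v{s}k\=unas and S.-N.~Tung, \emph{Finiteness properties of the category of mod $p$ representations of $\GL_2(\qp)$}, Forum Math. Sigma \textbf{9} (2021).
\bibitem[Pr]{Pr} \emph{Proportion of Hecke eigenforms with nonzero central $L$-values}, parts I and II, arXiv:2612.44066 and arXiv:2612.44072.
\bibitem[Ra]{Ra} M.~Rapoport, \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compositio Math. \textbf{36} (1978).
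\bibitem[Wa85]{Wa85} J.-L.~Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de symétrie}, Compositio Math. \textbf{54} (1985).
\bibitem[Wa91]{Wa91} J.-L.~Waldspurger, \emph{Correspondances de Shimura et quaternions}, Forum Math. \textbf{3} (1991).
\end{thebibliography}

\end{document}
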